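\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Log}{Log}

\title{Instantons, surgery number, and homology cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
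We prove that the homology cobordism group is not generated by homology spheres of bounded Dehn surgery number. For every $m$, its quotient by the subgroup generated by all Dehn surgeries on links with at most $m$ components contains $\Z^\infty$. We prove the same for homology spheres of bounded Heegaard genus, and more generally for those whose fundamental groups have bounded rank.

The first result uses mod $2$ equivariant instanton theory with its Chern--Simons filtration. The surgery number bounds the boundary depth of a deformed equivariant complex, and this bound survives arbitrary connected sums. It is violated by surgeries on links with many non-zero triple linking numbers, whose flat connections near the trivial one are governed by a cubic matrix model.
\end{abstract}

\tableofcontents

\section{Introduction}

Instanton gauge theory gave the first proof that the homology cobordism group $\Theta^3_\Z$ is not finitely generated. The Brieskorn spheres $\Sigma(2,3,6n-1)$, which are surgeries on a trefoil, are linearly independent \cite{Fur90,FS90}. The Chern--Simons filtration on instanton Floer homology has since produced many more independent families of surgeries \cite{NST24,DIS25}. It is harder to decide whether a given family of homology spheres generates the whole group; see the surveys \cite{Man18,Hom23}. Hyperbolic homology spheres do, by a theorem of Myers \cite{Mye83}. Seifert homology spheres do not, by work of Hendricks, Hom, Stoffregen and Zemke \cite{HHSZ20}. Mares, Nozaki and Taniguchi recently extended this to graph homology spheres \cite{MNT26}.

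Every $3$-manifold has a surgery description and a Heegaard splitting, and each of these gives an exhaustive filtration of $\Theta^3_\Z$ by subgroups. We show that every term of either filtration has infinite corank.

\subsection*{Dehn surgery number}

The \emph{Dehn surgery number} $S_D(Y)$ is the least number of components of a link in $S^3$ on which some rational surgery gives $Y$; see \cite{Auc97}. Until recently no homology sphere was known to have $S_D>2$. Daemi, Liu and Miller Eismeier \cite{DLME26} proved that Fr{\o}yshov's homology cobordism invariant $q_3$ \cite{Fro23} satisfies $|q_3|\le S_D$, and deduced that $S_D(\#_nP)=n$ for the Poincar\'e sphere $P$.

Let $\Theta_m\subset\Theta^3_\Z$ be the subgroup generated by the homology spheres with $S_D\le m$. The manifolds $\#_nP$ all lie in $\Theta_1$, so the size of $q_3$ does not obstruct membership in any $\Theta_m$. Our main result is the following.

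\begin{thm}\label{thm:main}
For every $m\geq 1$, the group $\Theta^3_\Z/\Theta_m$ contains a subgroup isomorphic to $\Z^\infty$.
\end{thm}

The examples are explicit. Start from an unlink with components $K_i$ for $1\le i\le N$ and $K_{ij}$ for $1\le i<j\le N$. Tie a Borromean tangle into each triple $K_i,K_j,K_{ij}$, and call the result $L_N$; see Section \ref{sec:links} for details. Write $Y_n(L)$ for the result of $(-1/n)$-surgery on every component of a link $L$. We show that $Y_n(L_{2k})$ has infinite order modulo $\Theta_m$ if $k>288m$ and $n$ is large.

\begin{cor}
For every $m$ there is a homology sphere $Y$ with the following property. Any homology sphere that is homology cobordant to a non-zero multiple of $Y$ has a prime summand with $S_D>m$.
\end{cor}

\subsection*{Heegaard genus}

Let $\Theta'_m\subset\Theta^3_\Z$ be generated by the homology spheres whose fundamental groups can be generated by $m$ elements. This subgroup contains all homology spheres of Heegaard genus at most $m$.

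\begin{thm}\label{thm:rank}
For every $m\geq1$, the group $\Theta^3_\Z/\Theta'_m$ contains a subgroup isomorphic to $\Z^\infty$. In particular, homology spheres of bounded Heegaard genus do not generate $\Theta^3_\Z$.
\end{thm}

Here the examples are Seifert spheres with many singular fibers. The proof is much shorter than that of Theorem \ref{thm:main}. It uses the orbifold moduli spaces of Fintushel and Stern \cite{FS85}, and was suggested by Daemi's computation of his $\Gamma$-invariant for such spheres \cite{Dae20}.

\subsection*{Homology cobordism invariants and the Chern--Simons filtration}

To prove Theorem \ref{thm:main} we use the framed instanton complex over $\F=\Z/2$, with the action of the Klein four-group $G\subset SO(3)$. From it we extract homology cobordism invariants
\[
0<a(Y)\le\Gamma_1(Y)\le\Gamma_2(Y)\le\cdots\le\infty .
\]
These are $G$-equivariant versions of the invariant $r_0$ of Nozaki, Sato and Taniguchi \cite{NST24} and of Daemi's $\Gamma$. Their definition is modelled on the filtered special cycles of Daemi, Imori, Sato, Scaduto and Taniguchi \cite{DIS25}. On $\Theta_m$ the numbers $\Gamma_k$ must grow linearly, at a rate that does not depend on the number of summands.

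\begin{thm}\label{thm:ineq}
If $[Y]\in\Theta_m$, then for all $k\ge1$ we have
\[
\Gamma_k(Y)\ \ge\ \frac{k}{18m}\,\min\{a(Y),\tfrac14\}.
\]
\end{thm}

For our examples, arbitrarily many of the invariants are within a fixed factor of each other.

\begin{thm}\label{thm:examples}
Fix $k\ge1$. For all sufficiently large $n$, the homology sphere $Y=Y_n(L_{2k})$ satisfies
\[
\frac{1}{24\pi^2n^3}\ \le\ a(Y)\ \le\ \Gamma_k(Y)\ \le\ \frac{16}{24\pi^2n^3}.
\]
\end{thm}

Theorem \ref{thm:ineq} comes from a bound on boundary depth in the sense of Usher \cite{Ush11}. The analogous use of torsion orders in knot Floer homology is due to Alishahi and Eftekhary \cite{AE20} and, for concordance, to Dai, Hom, Stoffregen and Truong \cite{DHST21}. The geometric input is that surgery on a loop is related to the class $w_3$ of the basepoint bundle. This phenomenon underlies the torsion invariants of Fintushel and Stern \cite{FS92} and the inequality of \cite{DLME26}.

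For Theorem \ref{thm:examples} we use Floer's holonomy perturbations to make $n$ a continuous parameter. A version of Struwe's monotonicity trick \cite{Str88} shows that, for suitable values of the parameter, the invariants are carried by representations very close to the trivial one. Such representations are controlled by Milnor's invariants, as observed by Rozansky \cite{Roz96}. For $L_N$ the resulting equations have only two non-zero critical values, and these do not depend on $N$.

\subsection*{Organization}

Section \ref{sec:framed} sets up the framed complex. Section \ref{sec:invts} defines $a$, $\Gamma_k$ and the depth. Theorem \ref{thm:ineq} is proved in Section \ref{sec:depth}, and Theorem \ref{thm:examples} in Section \ref{sec:links}. Theorems \ref{thm:main} and \ref{thm:rank} are proved in Section \ref{sec:applications}.

\section{Framed instanton theory}\label{sec:framed}

We use a finite model for the framed instanton complex of Miller Eismeier \cite{ME19}, in which only the action of $G$ is kept. We first describe the algebra, and then the perturbations and cobordism maps needed later. Homology spheres are oriented integer homology $3$-spheres.

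\subsection{$G$-complexes and equivariant complexes}

Let $G\subset SO(3)$ be generated by $g_1=\operatorname{diag}(-1,1,-1)$ and $g_2=\operatorname{diag}(1,-1,-1)$.

\begin{defn}\label{def:complex}
A \emph{$G$-complex} is a $\Z$-graded chain complex $(C,d)$ over $\F[U^{\pm1}][G]$, with $\deg U=8$, together with a homogeneous $\F$-basis and a real-valued function $\ell$ on this basis, called the \emph{level}. We extend $\ell$ to sums by taking maxima, and require the following.
\begin{itemize}
\item[(i)] $U$ and $G$ permute the basis with finitely many orbits, and $\ell(Uc)=\ell(c)+1$, $\ell(gc)=\ell(c)$.
\item[(ii)] There is a basis element $\theta$ of degree and level $0$ that is fixed by $G$. The action of $G$ is free on the basis elements other than the $U^j\theta$. These are called \emph{irreducible}.
\item[(iii)] $d$ is \emph{filtered}, meaning that it does not increase $\ell$. Its matrix entries to and from $\theta$ strictly decrease $\ell$.
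\end{itemize}
\end{defn}

Write $\theta^*(c)$ for the coefficient of $\theta$ in $c$. A \emph{local map} $f:C\to C'$ is a filtered chain map of degree $0$ over $\F[U^{\pm1}][G]$ with $\theta^*(f\theta)=1$. Two $G$-complexes are \emph{locally equivalent} if there are local maps in both directions. The tensor product over $\F[U^{\pm1}]$ of two $G$-complexes, with the diagonal action, is a $G$-complex.

A $G$-invariant element $z\in C_0$ has the form $\theta^*(z)\theta+\sum_ggu$. So every $G$-invariant functional $\phi:C_0\to\F$ satisfies
\begin{equation}\label{eq:pairing}
\phi(z)=\theta^*(z)\,\phi(\theta).
\end{equation}
In particular, a composition of local maps is local.

The \emph{equivariant complex} of $C$ is
\[
\wh C=C\otimes\F[x,y],\qquad \wh d=d+x(1+g_1)+y(1+g_2).
\]
We give $x,y$ level $0$, write $\wh C^{\le b}$ for the elements of level at most $b$, and set $\fm=(x,y)$.

\begin{lem}\label{lem:kunneth}
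The formula $\Phi(c\otimes c'\,x^iy^j)=c\otimes g_1^ig_2^jc'\,x^iy^j$ defines a chain isomorphism
\[
\Phi:\wh{C\otimes C'}\longrightarrow\wh C\otimes_{\F[U^{\pm1},x,y]}\wh C'.
\]
It is linear over $\F[U^{\pm1},x^2,y^2]$, and preserves both the level and the degree in $x,y$.
\end{lem}

\begin{proof}
The map $\Phi$ is an involution that commutes with $d$ and with the actions of $G$ on both factors. It conjugates $x$ to $x(1\otimes g_1)$. Hence it conjugates $x(1+g_1\otimes g_1)$ to
\[
x(1\otimes g_1+g_1\otimes1)=x(1+g_1)\otimes1+1\otimes x(1+g_1).
\]
The same holds for $y$ and $g_2$.
\end{proof}

\subsection{Holonomy perturbations}

Let $Y$ be a homology sphere, and $\theta$ the trivial $SU(2)$ connection. Normalize the Chern--Simons functional by $\cs(\theta)=0$ and $d\cs_B(b)=-\frac1{4\pi^2}\int_Y\tr(b\wedge F_B)$. It has period $1$.

Identify $SU(2)$ with the unit quaternions and its Lie algebra with $\R^3$. Fix a smooth non-decreasing function $\psi$ on $[0,\pi]$ that equals $r^2/2$ for $r\le\pi/2$ and is constant near $\pi$. For $|\xi|\le\pi$ set
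\[
\eta(\exp\xi)=\psi(|\xi|),\qquad \Log(\exp\xi)=\psi'(|\xi|)\,\xi/|\xi| .
\]
We build $\psi$ from the cutoff $e^{-1/r}$, so that it is definable in the o-minimal structure $\R_{\rm an,exp}$. We use three facts from \cite{DM96}. A definable set has finitely many components, each connected by definable paths. Definable paths are piecewise $C^1$. Finally, a definable family over $\R$ is definably trivial over each interval in the complement of some finite set.

A \emph{tube datum} $\nu$ consists of disjoint solid tori $V_i=D^2\times S^1\subset Y$, oriented as $Y$ is, and $2$-forms $\nu_i$ supported in the interior of $D^2$. We require each fiber $\lambda_i\subset\partial V_i$ to be null-homologous in the exterior $E$ of $\bigcup V_i$. The numbers $s_i=\int\nu_i$ are the \emph{masses}. A \emph{unit datum} has $\nu_i\ge0$ and $s_i=1$ for all $i$. Define
\[
H_\nu(B)=\frac1{2\pi^2}\sum_i\int_{D^2}\eta\big(\Hol_{\{z\}\times S^1}B\big)\,\nu_i(z),\qquad f_\nu=\cs-H_\nu .
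\]
Then $df_\nu(b)=-\frac1{4\pi^2}\int\tr(b\wedge(F_B-P_B))$, where $P_B$ is, up to sign, $\nu_i\otimes\Log\Hol$ on $V_i$. Note that $P_B$ has no component along the fibers.

\begin{lem}\label{lem:crit}
Modulo gauge, the critical points of $f_\nu$ are the conjugacy classes of representations $\rho:\pi_1(E)\to SU(2)$ with
\begin{equation}\label{eq:crit}
\rho(\partial D^2_i)=\exp\big(s_i\Log\rho(\lambda_i)\big)\quad\text{for all }i.
\end{equation}
At such a point every fiber of $V_i$ has holonomy conjugate to $\rho(\lambda_i)$. There are finitely many critical values modulo $\Z$. The only reducible critical point is $\theta$, and it is non-degenerate.
\end{lem}

\begin{proof}
The description of critical points is due to Floer; see \cite{BD95} and \cite[\S2]{KM04}. We check the constant. On $V_i$ a critical point has the form $\mathbf i(\beta+q\,d\vartheta)$, with $\vartheta\in\R/\Z$, $q\in[0,\pi]$ constant, and $\beta$ a $1$-form on $D^2$. Varying $q$ by a function $\dot q$ changes $\cs$ by $\frac1{2\pi^2}\int\dot q\,d\beta$ and changes $H_\nu$ by $\frac1{2\pi^2}\int\dot q\,\psi'(q)\nu_i$. So $d\beta=\psi'(q)\nu_i$, which gives \eqref{eq:crit}. This description also lets us choose the connection to vary smoothly along paths of pairs $(\rho,\nu)$.

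The solutions of \eqref{eq:crit} form a definable set, so the critical values are finite in number modulo $\Z$. An abelian $\rho$ kills every $\lambda_i$, hence every $\partial D^2_i$, and so is trivial. Finally, let $b$ lie in the kernel of the Hessian at $\theta$. Then $db$ vanishes on $E$, and on $V_i$ it is a multiple of $\nu_i\oint b$, where $\oint$ is integration along the fibers. As $db$ has no component along the fibers, $\oint b$ is constant on $V_i$. It is zero because $\lambda_i$ bounds in $E$. Thus $b$ is closed, and hence exact.
\end{proof}

\subsection{$G$-complexes from instantons}

We use the following standard facts about moduli spaces of connections framed at a basepoint; see \cite[Chapters 4, 5]{Don02} and \cite[Part 1]{ME19}. Their proofs do not depend on the number of ends.
\begin{itemize}
\item[(A1)] After an arbitrarily small \emph{auxiliary} holonomy perturbation, vanishing near the reducibles, all irreducible critical points are non-degenerate and all irreducible solutions are regular. The same holds for solutions in one-parameter families.
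\item[(A2)] A sequence of solutions of bounded energy has a subsequence converging to a broken solution with bubbles. Energy is additive, and so is the index if each breaking at $\theta$ is counted as $3$. A bubble accounts for energy $1$ and index $8$.
\item[(A3)] Near a once-broken framed solution with regular pieces, the compactified moduli space is a collar on the fiber product of the two framed moduli spaces. This includes breaking at $\theta$.
\end{itemize}

Choose a metric on $Y$ and an auxiliary perturbation of $f_\nu$, and work modulo gauge transformations of degree zero. The framed critical set consists of the lifts $U^j\theta$ of the trivial connection, together with free $SO(3)$-orbits. On each free orbit choose a generic Morse function and metric pulled back from $SO(3)/G$, compatibly with $U$. Let $C(Y,\nu)$ have as basis the $U^j\theta$ and the critical points of these Morse functions. The degree of a critical point is its Morse index plus the Floer index of its orbit. Its level is the critical value of $f_\nu$ nearest to its perturbed critical value. We write $C(Y)$ when $\nu=0$.

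The differential counts isolated \emph{cascades}, as in \cite{Fra04}. These are chains of Morse flow segments on the free orbits, alternating with non-constant framed instantons modulo translation. The group $G$ acts freely on cascades, so there is no obstruction to equivariant transversality. That $d^2=0$ follows from the count of ends in the proof of Proposition \ref{prop:cob}. A trajectory of very small energy stays near the critical set of $f_\nu$, in which $\theta$ is isolated. So $C(Y,\nu)$ is a $G$-complex once the auxiliary perturbation is small. From now on auxiliary perturbations are taken small relative to the finitely many manifolds and cobordisms under discussion.

Now let $W$ be a connected cobordism between homology spheres with tube data. Attach cylindrical ends, and choose a metric. Suppose that the supports of the incoming and outgoing data are joined by disjoint tubes $\R\times D^2\times S^1$, carrying forms $\nu_t$ that interpolate between them. Put $\cF_A=F_A-P_A$ and consider the equation $\cF_A^+=0$. For any connection $A$ with limits $\alpha,\beta$, expanding $\tr(\cF_A\wedge\cF_A)$ gives
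\[
f_{\rm in}(\alpha)-f_{\rm out}(\beta)=\frac1{8\pi^2}\big(\|\cF_A^-\|^2-\|\cF_A^+\|^2\big)+\int_\R H_{\dot\nu_t}(A_t)\,dt .
\]
We call the cobordism \emph{monotone} if the last integral is at least $-\frac1{16\pi^2}\|\cF_A\|^2$ for all $A$. This is automatic if $\dot\nu_t\ge0$. A monotone cobordism satisfies
\begin{equation}\label{eq:energy}
f_{\rm in}(\alpha)-f_{\rm out}(\beta)\ge\frac1{16\pi^2}\big(\|\cF_A^-\|^2-3\|\cF_A^+\|^2\big).
\end{equation}

\begin{prop}\label{prop:cob}
Let $W$ be a monotone cobordism with at most three ends and with $H_1(W;\Z)=0$, $b^+(W)=0$. Then there is a local map from the tensor product of the complexes of its incoming ends to that of its outgoing ends.
\end{prop}

\begin{proof}
We first show that the trivial connection is regular. Let $b$ be a decaying solution of the linearized equation, and apply \eqref{eq:energy} to $A=\epsilon b$ with $\epsilon\to0$. It follows that the whole linearization of $\cF_A$ vanishes on $b$. As in Lemma \ref{lem:crit}, $\oint b$ is constant on each tube. It is zero because $b$ decays, so $b$ is closed and hence exact. Scaling $\nu_t$ to zero keeps the limits non-degenerate, so the index is $-3$. Therefore the cokernel vanishes. The same reasoning shows that an abelian solution with $c_1=0$ is trivial. Any other abelian solution has index $-8c_1^2-3\ge5$.

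Join the basepoints of the ends by a tree in $W$, and compare framings by parallel transport. Define the map by counting isolated configurations that consist of a framed solution on $W$ with a cascade attached at each end. Apart from the reducibles just discussed, $G$ acts freely on the solutions, so the matching conditions can be made transverse equivariantly.

Consider a space of such configurations of dimension at most $1$. Each end imposes at most three conditions. So every irreducible solution that occurs has framed index at most $10$, and unframed index at most $7$. By (A2), its limits contain no bubbles and no non-trivial abelian solutions. By (A3), breaking of an instanton at a free orbit is matched with the collapse of a Morse segment. The remaining ends of the one-dimensional spaces are breakings at basis elements. This gives the chain map identity.

Inequality \eqref{eq:energy} holds up to the size of the auxiliary perturbations. Since the critical values are discrete, the map is filtered. Among the isolated configurations from $\theta$ to $\theta$, all but the trivial connection come in free $G$-orbits. So the map is local.
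\end{proof}

\begin{cor}\label{cor:maps}
The local equivalence class of $C(Y,\nu)$ is independent of the auxiliary choices, and that of $C(Y)$ depends only on $[Y]\in\Theta^3_\Z$. The complex of a connected sum is locally equivalent to the tensor product of the complexes of the summands. If $\nu\le\nu'$ on the same solid tori, there is a local map $C(Y,\nu)\to C(Y,\nu')$.
\end{cor}

\section{Numerical invariants of $G$-complexes}\label{sec:invts}

In this section we define $a$ and $\Gamma_k$, describe how they vary with a tube datum, and relate them to boundary depth.

\subsection{The invariants $a$ and $\Gamma_k$}

A \emph{special cycle} is a $G$-invariant cycle $z\in C_0$ with $\theta^*(z)=1$ and $\ell(z)=0$. For $r>0$, an \emph{$r$-functional} is a $G$-invariant map $\phi:C_0\to\F$ with $\phi(\theta)=1$, such that $\phi$ vanishes in levels $<0$ and $\phi d$ vanishes in levels $<r$.

\begin{defn}
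For a $G$-complex $C$ and $k\ge0$, set
\begin{align*}
a(C)&=\sup\{r\mid C\text{ has an $r$-functional}\},\\
\Gamma_k(C)&=\inf\{b\ge0\mid\text{some special cycle lies in }\wh d\,\wh C^{\le b}+\fm^k\wh C^{\le b}\}.
\end{align*}
\end{defn}

\begin{prop}\label{prop:props}
These invariants have the following properties.
\begin{itemize}
\item[(i)] $0<a\le\Gamma_1\le\Gamma_2\le\cdots$, and each finite term is the level of a basis element. If some $\Gamma_k$ is finite, then $\Gamma_0=0$.
\item[(ii)] If there is a local map $C\to C'$, then $a(C')\le a(C)$ and $\Gamma_k(C')\le\Gamma_k(C)$.
\item[(iii)] $a(C\otimes C')\ge\min\{a(C),a(C')\}$ and $\Gamma_{k+k'}(C\otimes C')\le\Gamma_k(C)+\Gamma_{k'}(C')$.
\end{itemize}
\end{prop}

\begin{proof}
By Definition \ref{def:complex}(iii), $\theta^*$ is an $r$-functional for small $r$. If $\Gamma_1<b$, then reducing modulo $\fm$ gives a special cycle $z=dc$ with $\ell(c)\le b$. By \eqref{eq:pairing}, any $r$-functional has $\phi(dc)=1$, so $r\le b$. The defining conditions only change when $r$ or $b$ crosses the discrete set of levels. This proves (i). Local maps push special cycles forward and pull $r$-functionals back, by \eqref{eq:pairing}. This proves (ii).

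The tensor product of two $r$-functionals is an $r$-functional. Suppose $z=\wh dc+e$ and $z'=\wh dc'+e'$ realize $\Gamma_k(C)$ and $\Gamma_{k'}(C')$. Then $e$ is a cycle, and
\[
z\otimes z'=\wh d(c\otimes z'+e\otimes c')+e\otimes e' .
\]
Now (iii) follows from Lemma \ref{lem:kunneth}.
\end{proof}

We write $a(Y,\nu)$ and $\Gamma_k(Y,\nu)$ for the invariants of $C(Y,\nu)$, and omit $\nu$ if it is zero.

\begin{lem}\label{lem:derivative}
Let $\nu\ge0$ be a tube datum. Let $c(s)$ be either $a(Y,s\nu)$ or $\Gamma_k(Y,s\nu)$ with $k\ge1$, and suppose $c(s_0)<1$. Then $c$ is non-increasing. For almost every $s>s_0$ there is an irreducible critical point $\rho_s$ of $f_{s\nu}$ with critical value $c(s)$ and with
\[
c'(s)=-H_\nu(\rho_s).
\]
Consequently $\int_{s_0}^{s_1}H_\nu(\rho_s)\,ds\le c(s_0)-c(s_1)<c(s_0)$ for all $s_1>s_0$.
\end{lem}

\begin{proof}
Monotonicity follows from Corollary \ref{cor:maps}. Over a bounded interval, the pairs $(s,\rho)$ solving \eqref{eq:crit} form a definable set. Away from finitely many $s$, there are therefore finitely many $C^1$ paths $\rho^j_s$ that meet every component of every fiber. The critical values are the integer translates of the corresponding $C^1$ functions $c_j(s)$. Since $\rho^j_s$ is critical, $c_j'(s)=-H_\nu(\rho_s^j)$.

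The function $c$ is differentiable almost everywhere, and its values are critical values. At a point $s$ of differentiability outside the finite set, choose distinct $s_i\to s$ at which $c$ agrees with one fixed translate of one $c_j$. The two functions then have the same value and derivative at $s$. The critical point is irreducible because $0<c(s)<1$.
\end{proof}

\subsection{Depth}

Let $\K$ be the fraction field of $\F[x,y][T^r:r\in\R]$, and set $U=T^{-1}$. For $t>0$, put
\[
\ell_t(x^iy^jT^r)=-(i+j)t-r .
\]
Extend this to sums by taking maxima, and to fractions by subtraction. Then $-\ell_t$ is a valuation on $\K$; let $\cO$ be its valuation ring. The complex $\wh C\otimes\K$ is finite-dimensional, with basis the basis elements $c$ of degrees $0,\dots,7$. Set $\ell_t(\sum k_cc)=\max(\ell_t(k_c)+\ell(c))$.

\begin{defn}
The \emph{depth} $\delta_t(C)$ is the least $\delta\ge0$ such that every boundary $e\in\wh C\otimes\K$ can be written as $\wh dc$ with $\ell_t(c)\le\ell_t(e)+\delta$.
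\end{defn}

The elements with $\ell_t\le0$ form a free $\cO$-module $C_\cO$ of odd rank, with basis $T^{\ell(c)}c$. By Smith normal form, $(C_\cO,\wh d)$ is a direct sum of copies of $\cO$ and of \emph{bars} $\cO\xrightarrow{T^l}\cO$. The depth is the largest length $l$ of a bar, or $0$ if there are none.

\begin{lem}\label{lem:depthsum}
$\delta_t(C\otimes C')\le\max\{\delta_t(C),\delta_t(C')\}$.
\end{lem}

\begin{proof}
Every element of $\K$ can be written with a square denominator. So the map $\Phi$ of Lemma \ref{lem:kunneth} extends to a chain isomorphism of the complexes over $\K$, linear over the subfield of squares and preserving $\ell_t$. It remains to note that the tensor product of bars of lengths $l\le l'$ is a sum of two bars of length $l$.
\end{proof}

\begin{prop}\label{prop:depthlower}
If $\Gamma_k(C)<kt$, then $a(C)\le\delta_t(C)$.
\end{prop}

\begin{proof}
Choose a special cycle $z$ that is homologous to an element $e\in\fm^k\wh C^{\le b}$ with $b<kt$. Then $\ell_t(e)<0$. So $z+e$ is a boundary with $\ell_t(z+e)=0$, and $z+e=\wh dc$ for some $c$ with $\ell_t(c)\le\delta_t(C)$.

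Extend an $r$-functional $\phi$ by zero to degrees $1,\dots,7$, and then $\K$-linearly. It does not increase $\ell_t$. By invariance $\phi\wh d=\phi d$, and this map lowers $\ell_t$ by at least $r$. Since $\phi(z)=1$ and $\ell_t(\phi e)<0$, we get
\[
0=\ell_t(\phi(z+e))=\ell_t(\phi\wh dc)\le\delta_t(C)-r.\qedhere
\]
\end{proof}

\section{Depth and Dehn surgery}\label{sec:depth}

The goal of this section is the following bound, from which we deduce Theorem \ref{thm:ineq}.

\begin{thm}\label{thm:depth}
Let $Y$ be a homology sphere with $S_D(Y)=m\ge1$. If $18mt<\frac14$, then $\delta_t(C(Y))\le18mt$.
\end{thm}

Write $Y=E\cup V_1\cup\dots\cup V_m$ and $S^3=E\cup V_1'\cup\dots\cup V_m'$, where $E$ is a link exterior and the other pieces are solid tori. Let $\gamma_j$ be the core of $V_j$. Each meridian of the link is freely homotopic in $Y$ to a power of some $\gamma_j$. Thus the $\gamma_j$ normally generate $\pi_1(Y)$.

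A \emph{cell} is a point of $\frac14\Z$ or a component of $\R\setminus\frac14\Z$. For a cell $J$, let $C^J$ be the subquotient complex of $C=C(Y)$ spanned by the irreducible basis elements with level in $J$. Let
\[
w=xy(x+y),
\]
which is the restriction of $w_3\in H^3(BSO(3);\F)$ to $G$. We will show that $w^{2m}$ is null-homotopic on each $\wh C^J$. All homotopies in this section are filtered and $\F[x,y]$-linear.

\subsection{Cutting down by holonomy}

Regard $\R\times Y$ as a cobordism, with any metric on $[-1,1]\times Y$ and with the auxiliary perturbation of the ends cut off before this region. The error in \eqref{eq:energy} does not depend on that metric. A solution between orbits in a cell $J$ has energy less than $\frac14$, so it cannot bubble. If $J$ is open, it cannot break at $\theta$, because $J$ contains no integer. If $J$ is a point we use the product metric. The energy is then so small that the solution stays near the irreducible flat connections, and again it cannot break at $\theta$.

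Join the loops $\{0\}\times\gamma_j$ to the basepoint. The imaginary parts of their holonomies define functions $\tau_1,\dots,\tau_{3m}$ on the framed moduli spaces. Each $\tau_j$ transforms under $G$ by one of the three coordinate characters of $\R^3$. Since $G$ acts freely, we may perturb the $\tau_j$ slightly and equivariantly to make all the conditions below transverse. Let $F_j:C^J\to C^J$ count the isolated configurations, as in Proposition \ref{prop:cob}, on which $\tau_1=\dots=\tau_j=0$. These are filtered equivariant chain maps. The continuation map $F_0$ is equivariantly homotopic to the identity.

\begin{lem}\label{lem:cutdown}
If $F_{3m}$ is equivariantly null-homotopic, then $w^{2m}$ is null-homotopic on $\wh C^J$.
\end{lem}

\begin{proof}
Let $h_j$ count the isolated configurations with $\tau_1=\dots=\tau_{j-1}=0$ and $\tau_j>0$. The boundary of the corresponding one-dimensional space gives $dh_j+h_jd=F_j$. If $g\in G$ preserves $\tau_j$, then $gh_jg=h_j$. If it reverses $\tau_j$, then $gh_jg=h_j+F_{j-1}$. Therefore
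\[
\wh dh_j+h_j\wh d=F_j+\omega_jF_{j-1},
\]
where $\omega_j$ is $xg_1$, $yg_2$ or $xg_1+yg_2$, according to the character of $\tau_j$. These operators commute with $\wh d$. It follows that $F_{3m}\simeq\wt w^{\,m}F_0\simeq \wt w^{\,m}$, with $\wt w=(xg_1)(yg_2)(xg_1+yg_2)$. Finally, $\wt w^{\,2}=w^2$.
\end{proof}

\subsection{Orbifold surgery on loops}

\begin{lem}\label{lem:null}
For every cell $J$, the data can be chosen so that $F_{3m}$ is equivariantly null-homotopic.
\end{lem}

\begin{proof}
Suppose first that $J$ is a point. A non-trivial representation of $\pi_1(Y)$ cannot send every $\gamma_j$ to $\pm1$, since these loops normally generate a perfect group. So the $\tau_j$ have no common zero near the compact set of irreducible flat connections, and $F_{3m}=0$.

Now let $J$ be open. We express $F_{3m}$ in terms of an orbifold cobordism that splits along $S^3$.

\medskip\noindent\emph{Step 1: the orbifold.}
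Since $m$ is minimal, $V_j$ and $V_j'$ have different meridians. So $V_j\cup V_j'$ is a lens space, possibly $S^3$. Let $Q_j$ be the double of the cone on this lens space along $V_j'$. It is an orbifold with boundary $V_j\cup V_j=S^1\times S^2$ and with the real cohomology of $D^2\times S^2$. Its orbifold fundamental group is generated by the cyclic isotropy group of either cone point.

Let $X^\circ$ be the complement in $\R\times Y$ of the neighborhoods $[-\frac12,\frac12]\times V_j\cong S^1\times D^3$ of the loops. Set $X=X^\circ\cup Q_1\cup\dots\cup Q_m$. The two ends of $X$ are separated by
\[
(\{0\}\times E)\cup V_1'\cup\dots\cup V_m'=S^3 .
\]
For $e\in\{\pm1\}^m$, glue the trivial $SO(3)$-bundles on $X^\circ$ and $Q_j$ by a loop in $SO(3)$ that is essential exactly when $e_j=-1$. Call the result $\mathcal P_e$, and use the determinant-one gauge group. The isotropy representations of $\mathcal P_e$ are trivial. So its only flat connection over $Q_j$ is the trivial one, which seen from $X^\circ$ has holonomy $e_j$ around $\gamma_j$.

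Because the isotropy is trivial, $\mathcal P_e$ descends to the underlying space of $X$, where $p_1$ is an integral class. Hence the Chern--Weil energy $\frac1{8\pi^2}\int\tr(F\wedge F)$ of any region with smooth boundary equals the Chern--Simons boundary term modulo $\frac14\Z$.

\medskip\noindent\emph{Step 2: the maps.}
Counting configurations on $(X,\mathcal P_e)$ defines a filtered equivariant chain map $F_e:C^J\to C^J$, which up to equivariant homotopy is independent of the metric. To see this, note that all solutions involved are irreducible and have energy less than $\frac14$. The only new source of non-compactness is bubbling at a cone point; see \cite{FS85,Fur90}.

Such a bubble is a non-flat instanton on $S^4/(\Z/q)$. It is irreducible, and is regular by the Weitzenb\"ock formula. Dilations show that its index is at least $1$. Its removal lowers the index by this amount plus the dimension of the centralizer of an isotropy representation. That dimension is at least $1$, because a cyclic subgroup of $SO(3)$ lies in a circle. Thus bubbling has codimension at least $2$. The path of basepoints avoids the cone points, so the matching conditions pass to the limit. Hence no bubbling occurs in spaces of dimension at most $1$, parametrized or not.

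\medskip\noindent\emph{Step 3: $F_e$ is null-homotopic.}
Stretch $X$ along the separating $S^3$. A solution from $\alpha$ to $\beta$ is then close to the trivial connection on some slice of the neck. The energy on each side of this slice is non-negative. By Step 1, the interval $[\ell(\beta),\ell(\alpha)]$ contains a point of $\frac14\Z$, up to an error that is small if the neck is long and the perturbation is small. But the levels in $J$ stay a fixed distance from $\frac14\Z$. So there are no such solutions, and $F_e=0$ for this metric.

\medskip\noindent\emph{Step 4: $F_{3m}=\sum_eF_e$ for suitable metrics.}
Stretch both $\R\times Y$ and $X$ along the $m$ copies of $S^1\times S^2$. We use the gluing theorem behind the formula for surgery on a loop \cite[Theorem 7.16]{Don02}; see also \cite{MMR94,DLVW22}. It says the following. The framed flat connections on $S^1\times S^2$ form a non-degenerate critical manifold $SU(2)$. A finite energy solution on $X^\circ$, with cylindrical ends attached, therefore converges exponentially and has a limiting holonomy in $SU(2)^m$. Fill in the ends along long necks. The irreducible solutions that are almost flat on the fillings are then parametrized, over compact sets where it is transverse, by the fiber product over $SU(2)^m$ of the framed moduli space of $X^\circ$ with the framed flat connections on the fillings. Holonomies and endpoint maps converge in $C^1$ as the necks grow. This holds for the fillings $S^1\times D^3$ and $D^2\times S^2$. It applies equally to $Q_j$, since the analysis on the filling is linearized at the trivial connection and sees only real cohomology.

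In our situation the energy in each filling, together with its neck, is close to a non-negative multiple of $\frac14$. It is also bounded above by a constant less than $\frac14$. So every solution is almost flat there. Choose the perturbation on $X^\circ$ so that the limiting holonomy is transverse to the points $e\in\{\pm1\}^m$ on all spaces of configurations. Then $F_e$ counts the isolated configurations on $X^\circ$ with limiting holonomy $e$.

Every flat connection on $S^1\times S^2$ extends uniquely over $S^1\times D^3$. The condition $\tau_1=\dots=\tau_{3m}=0$ says that the holonomy around the cores lies in $\{\pm1\}^m$. So $F_{3m}$ counts the same configurations as $\sum_eF_e$. By Steps 2 and 3, this sum is equivariantly null-homotopic.
\end{proof}

\subsection{The bound on depth}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
By Lemmas \ref{lem:cutdown} and \ref{lem:null}, $w^{2m}$ is null-homotopic on each $\wh C^J$. Choose the homotopies compatibly with $U$. Let $h:\wh C\to\wh C$ be their direct sum, extended by zero on the $U^j\theta$, and put
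\[
D=w^{2m}+\wh dh+h\wh d .
\]
This is a filtered chain map. Every non-zero matrix entry of $D$ whose source or target is irreducible goes from one cell to a strictly lower cell. Let $\Pi$ be the projection to the span of the $U^j\theta$, and let $\Pi'=1+\Pi$. Then
\[
D^3=\big(D\Pi D^2+D\Pi'D\Pi D\big)+D\Pi'D\Pi'D .
\]
On $C_\cO$ the term in parentheses has rank at most $2$. Each contribution to the last term passes through four different cells, and so crosses a whole open cell. That term is therefore divisible by $T^{1/4}$. Also $D^3$ is homotopic to $w^{6m}$ over $\cO$, and $w^{6m}$ has valuation $18mt$.

Suppose $C_\cO$ has a bar of length $l>18mt$. Since its rank is odd, it also has a summand $\cO$ with zero differential. Together these form a direct summand of rank $3$ on which $\wh d$ is divisible by $T^l$. Restrict and project to this summand. We find that $w^{6m}$ times the $3\times3$ identity matrix is congruent modulo $T^{\min\{l,1/4\}}$ to a matrix of rank at most $2$. Dividing by $w^{6m}$ gives a singular matrix that is congruent to the identity modulo the maximal ideal of $\cO$. This is a contradiction.
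\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ineq}]
The number $S_D$ is unchanged by reversing orientation. So $C(Y)$ is locally equivalent to a tensor product $C=\bigotimes C(Y_i)$ with $1\le S_D(Y_i)\le m$. If the inequality fails, we can choose $t$ with
\[
\Gamma_k(C)<kt,\qquad 18mt<\min\{a(C),\tfrac14\}.
\]
Proposition \ref{prop:depthlower}, Lemma \ref{lem:depthsum} and Theorem \ref{thm:depth} then give $a(C)\le\delta_t(C)\le18mt$, a contradiction.
\end{proof}

\section{Surgeries on the links $L_N$}\label{sec:links}

We now prove Theorem \ref{thm:examples}. We first describe the critical points near the trivial connection, which gives the lower bound. The upper bound starts from a single instanton on the Poincar\'e sphere and is improved in stages.

\subsection{Small representations}

Let $N=2k$, and start from an unlink with components $K_i$ and $K_{ij}$ as in the introduction. First replace the $k$ triples $K_{2l-1},K_{2l},K_{2l-1,2l}$ by split copies of the Borromean rings. Then treat each remaining pair $i<j$ in turn. Choose a ball meeting the link in three trivial arcs, one each from $K_i$, $K_j$, $K_{ij}$, and replace these arcs by a Borromean string link. Any link obtained in this way serves as $L_N$.

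A Borromean string link becomes trivial when a strand is erased. So $L_{2k}$ contains as a sublink the split union of $k$ copies of the Borromean rings $L_2$. All linking numbers of $L_N$ vanish. For suitable orientations, its longitudes and meridians satisfy
\begin{equation}\label{eq:longitudes}
\lambda_{ij}\equiv[\mu_i,\mu_j],\qquad\lambda_i\equiv\prod_{j\ne i}[\mu_j,\mu_{ij}]
\end{equation}
modulo the third term of the lower central series, where $\mu_{ji}=\mu_{ij}^{-1}$. We use the letter $I$ for either kind of index.

The surgery tori of $Y_n(L_N)$ are products $D^2\times S^1$ with $\partial D^2=\mu_I\lambda_I^{-n}$ and fiber $\lambda_I$. All tube data in this section are supported on these tori. For a critical point $\rho$, put
\[
H(\rho)=\frac1{2\pi^2}\sum_I\eta(\rho(\lambda_I)).
\]
This is $H_\nu(\rho)$ for any unit datum $\nu$. Suppose all masses equal $s$, and set $\sigma=n+s$. If $H(\rho)<\frac1{16}$, then \eqref{eq:crit} reads
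\begin{equation}\label{eq:small}
\rho(\lambda_I)=\exp\zeta_I,\qquad\rho(\mu_I)=\exp(\sigma\zeta_I),\qquad H(\rho)=|\zeta|^2/4\pi^2 ,
\end{equation}
where $|\zeta|^2=\sum|\zeta_I|^2$. These equations depend on $n$ and the tube datum only through $\sigma$.

\begin{lem}\label{lem:small}
Given $N$ and $M$, there is $\sigma_0$ with the following property. If $\sigma\ge\sigma_0$, then any irreducible critical point with $H(\rho)\le M\sigma^{-4}$ satisfies
\[
\frac1{8\pi^2\sigma^4}\le H(\rho)\le\frac1{4\pi^2\sigma^4},
\]
and its critical value is congruent modulo $\Z$ to a number in $(0,\frac1{12\pi^2\sigma^3}]$.
\end{lem}

\begin{proof}
Put $u=2\sigma^2\zeta$. This vector is bounded, and it is non-zero because the meridians normally generate. Every Wirtinger generator is conjugate to a meridian, so its image is within $O(|u|/\sigma)$ of $1$. The Lie bracket on $\R^3$ is twice the cross product. Setting $u_{ji}=-u_{ij}$, we obtain from \eqref{eq:longitudes} and \eqref{eq:small}
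\[
u_{ij}=u_i\times u_j+O(|u|^3/\sigma),\qquad u_i=\sum_ju_j\times u_{ij}+O(|u|^3/\sigma).
\]
In particular $|u|$ is bounded away from zero. Any limit as $\sigma\to\infty$ is a non-zero solution of these equations without the error terms.

For such a solution consider the symmetric $3\times3$ matrix $S=\sum_ju_ju_j^{\mathsf T}$. We have
\[
u_i=\sum_ju_j\times(u_i\times u_j)=(\tr S-S)u_i .
\]
So every non-zero eigenvalue of $S$ equals $\tr S-1$. The eigenvalues are therefore $(1,1,0)$ or $(\frac12,\frac12,\frac12)$. The sum $\sum_{i<j}|u_i\times u_j|^2$ is their second elementary symmetric function. Hence $|u|^2$ is $2+1$ or $\frac32+\frac34$. For large $\sigma$ we get $2\le|u|^2\le4$, which is the first claim.

The pairs $(\sigma,\rho)$ under consideration form a definable set. After increasing $\sigma_0$, each of them lies on a piecewise $C^1$ path of such pairs, defined for all $\sigma'\ge\sigma$. Realize this path on the fixed manifold $Y_n(L_N)$ by adding $\sigma'-\sigma$ times a unit datum to the given datum. As $\sigma'\to\infty$, the critical connections converge to $\theta$ and the perturbation term tends to $0$. So the critical value tends to an integer. Its derivative along the path is $-H$. The original critical value is thus congruent to $\int_\sigma^\infty H\,d\sigma'$, and the second claim follows from the first.
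\end{proof}

\begin{prop}\label{prop:lower}
For all sufficiently large $n$, we have $a(Y_n(L_N))\ge\frac1{24\pi^2n^3}$.
\end{prop}

\begin{proof}
We may assume $a(Y_n(L_N))<1$. Apply Lemma \ref{lem:small} with $M=1$. For $\sigma\ge n\ge\sigma_0$, every irreducible critical point has $H\ge1/(8\pi^2\sigma^4)$. Now Lemma \ref{lem:derivative}, applied to a unit datum with $s_0=0$, gives
\[
a(Y_n(L_N))\ge\int_n^\infty\frac{d\sigma}{8\pi^2\sigma^4}=\frac1{24\pi^2n^3}.\qedhere
\]
\end{proof}

\subsection{The Poincar\'e sphere}

The manifold $P=Y_1(L_2)$ is $\Sigma(2,3,5)$, which is also $(-1)$-surgery on the left-handed trefoil.

\begin{lem}\label{lem:P}
$\Gamma_1(P)\le\frac1{120}$.
\end{lem}

\begin{proof}
Up to the action of $U$ there are two free orbits. Their indices are $1$ and $5$, and their levels are $\frac1{120}$ and $\frac{49}{120}$. For the round metric there is exactly one trajectory from the first to $\theta$, namely the quotient of the standard instanton on $S^4$ \cite{FS90,Aus95}.

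Let $c$ be a minimum on the first orbit. Then $dc=\theta+e$, where $e$ is a sum of maxima on the orbit of index $-3$. That orbit has negative level. A trajectory leaving $\theta$ ends on an orbit of index at most $-4$, so $d^2c=0$ shows that $e$ is a cycle in the Morse complex of its orbit. Thus $e$ is zero or the fundamental cycle, and is $G$-invariant. So $dc$ is a special cycle.
\end{proof}

\begin{prop}\label{prop:block}
There is $s_*$ such that $\Gamma_1(P,s\nu)\le s^{-3}$ for every unit datum $\nu$ and every $s\ge s_*$.
\end{prop}

\begin{proof}
Put $\sigma=1+s$. We first perturb on only one of the three tori. Its exterior in $P$ is the exterior of the left-handed trefoil, and every irreducible representation there satisfies $\rho(\lambda)=-\rho(\mu)^6$. If $\rho(\lambda)=\exp\zeta$ with $|\zeta|\le\pi/2$, then \eqref{eq:crit} gives $\exp((6\sigma-1)\zeta)=-1$. So in all cases the angle of $\rho(\lambda)$ is at least $\pi/(6\sigma-1)$. Apply Lemmas \ref{lem:derivative} and \ref{lem:P}, and then switch on the other two tori using Corollary \ref{cor:maps}. For $s\ge0$ we find
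\begin{equation}\label{eq:trefoil}
\Gamma_1(P,s\nu)\le\frac1{120}-\int_1^\sigma\frac{d\sigma'}{4(6\sigma'-1)^2}=\frac1{24(6\sigma-1)}\le\frac1{120\sigma}.
\end{equation}

Now let $\sigma_1$ be large. By \eqref{eq:trefoil} and Lemma \ref{lem:derivative}, for some $\sigma\in[\sigma_1,2\sigma_1]$ the number $\Gamma_1(P,s\nu)$ is the critical value of an irreducible $\rho$ with $H(\rho)\le1/(120\sigma_1^2)$. In the notation of \eqref{eq:small}, the angles $\vartheta_I=\sigma|\zeta_I|$ of the three meridians satisfy
\[
\vartheta_I\le4\pi/\sqrt{120}<\pi/2 .
\]
We claim that $\vartheta_I\le3/(2\sigma)$.

Let $I,J,K$ be the three indices. In the Wirtinger presentation of the Borromean rings, $\rho(\lambda_I)=ghg^{-1}h^{-1}$, where $g,h$ are $\rho(\mu_J)^{\pm1},\rho(\mu_K)^{\pm1}$ in some order. If one $\zeta_I$ vanished, all would vanish and $\rho$ would be trivial. So the axes $v_I=\zeta_I/|\zeta_I|$ are defined. The element $g^{-1}\rho(\lambda_I)$ is conjugate to $g^{-1}$, and $\rho(\lambda_I)h$ is conjugate to $h$. Comparing real parts gives
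\[
|v_I\cdot v_J|=\tan(|\zeta_I|/2)\cot\vartheta_J\le\frac{\vartheta_I}{\sigma\vartheta_J}\qquad\text{for all }I\ne J .
\]
By symmetry $|v_I\cdot v_J|\le1/\sigma\le\frac12$. Therefore
\[
\frac{\vartheta_I}\sigma\ge|\rho(\lambda_I)-1|=|gh-hg|=2\sin\vartheta_J\sin\vartheta_K\,|v_J\times v_K|\ge\tfrac23\vartheta_J\vartheta_K .
\]
Multiplying two of these inequalities proves the claim.

It follows that $H(\rho)\le\sigma^{-4}$. By Lemma \ref{lem:small} and monotonicity, $\Gamma_1(P,(2\sigma_1-1)\nu)\le1/(12\pi^2\sigma_1^3)$. This is less than $(2\sigma_1-1)^{-3}$, and none of the estimates depends on $\nu$.
\end{proof}

\subsection{Trading perturbations for surgeries}

Increasing the masses by $1$ has the same effect on \eqref{eq:small} as increasing $n$ by $1$. The next lemma is a weak form of this relation at the level of complexes: a $2$-handle can absorb a definite decrease in mass.

\begin{lem}\label{lem:trade}
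There is $\varepsilon\in(0,\frac12]$ with the following property. For all $N$ and $n\ge2$ there are unit data $\nu$, $\nu'$ and a local map
\[
C(Y_1(L_N),s\nu)\longrightarrow C(Y_n(L_N),-s\nu'),\qquad s=\varepsilon(n-1).
\]
\end{lem}

\begin{proof}
Let $Z$ be the trace of $(-1)$-surgery on a fiber of $D^2\times S^1$. Over the complement $D'$ of a small disk, we identify it with $[-1,2]\times D'\times S^1$. Fix a metric on $Z$ that is a product near the boundary. Choose a disk $D_0$ that can be translated off itself within the interior of $D'$. Let $\nu_0\ge0$ be a form of mass $1$ supported in $D_0$. We claim that there is a constant $C_0$ such that
\begin{equation}\label{eq:holbound}
\int_0^1H_{\nu_0}(A_t)\,dt\le C_0\|\cF_A\|^2_{L^2(Z)}
\end{equation}
for all $A$, whenever $\nu_t$ is a time-dependent multiple of $\nu_0$.

For $p\in[0,1]\times D_0$, the fiber over $p$ bounds a singular disk $\Delta$ made of two parts. The first is the annulus of fibers swept out by the translation. The second is a null-homotopy over the handle, disjoint from the tube $[-1,2]\times D_0\times S^1$. The form $P_A$ pulls back to zero on both parts. So the angle of the holonomy around the fiber is at most a constant times $\int_\Delta|\cF_A|$.

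Let the null-homotopies depend smoothly on $p$, and on further parameters in a closed ball, so that the total evaluation map to $Z$ is a submersion. On the annuli, and near the boundary of the null-homotopies, this already holds by varying $p$. The push-forward of Lebesgue measure under such a map has bounded density. Squaring the estimate for the angle, applying Cauchy--Schwarz and integrating over all parameters gives \eqref{eq:holbound}.

Fix a function $\chi$ equal to $1$ for $t\le0$ and to $-1$ for $t\ge1$. Set $\nu_t=\varepsilon\chi(t)\nu_0$, with $\varepsilon C_0\max|\chi'|\le1/(16\pi^2)$. Perform $(-1)$-surgery on $n-1$ parallel fibers in each surgery torus of $Y_1(L_N)$. This preserves the fibrations and produces $Y_n(L_N)$. The trace is negative definite with $H_1=0$. Give it a metric in which the handles lie in disjoint isometric copies of $Z$, and put the forms $\nu_t$ in each copy. By \eqref{eq:holbound} this cobordism is monotone. The incoming and outgoing masses are $\pm\varepsilon(n-1)$, so Proposition \ref{prop:cob} applies.
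\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
The lower bound is Proposition \ref{prop:lower}. For the upper bound write $Y_n=Y_n(L_{2k})$, and take $s,\nu,\nu'$ from Lemma \ref{lem:trade}.

Attaching $(-1)$-framed handles along the components outside the $k$ split Borromean sublinks gives a negative definite cobordism $\#_kP\to Y_1$. It is a product on the $3k$ surgery tori of $\#_kP$. Carry the restriction of $s\nu$ through this cobordism, and then switch on the remaining tori. Propositions \ref{prop:props} and \ref{prop:block} and Lemma \ref{lem:trade} give, for large $n$,
\[
\Gamma_k(Y_n,-s\nu')\le\Gamma_k(Y_1,s\nu)\le ks^{-3}<1 .
\]

Now apply Lemma \ref{lem:derivative} on the interval $[-s,0]$. For some $s'$ in this interval, $\Gamma_k(Y_n,s'\nu')$ is the critical value of an irreducible $\rho$ with $H(\rho)\le ks^{-4}$. Put $\sigma=n+s'$. Then $n/2\le\sigma\le n$ and $s\ge\varepsilon\sigma/2$. So $H(\rho)\le M\sigma^{-4}$ with $M=k(2/\varepsilon)^4$, which is independent of $n$. For large $n$, Lemma \ref{lem:small} gives
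\[
\Gamma_k(Y_n)\le\Gamma_k(Y_n,s'\nu')\le\frac1{12\pi^2\sigma^3}\le\frac{16}{24\pi^2n^3}.\qedhere
\]
\end{proof}

\section{Applications}\label{sec:applications}

We now prove Theorems \ref{thm:main} and \ref{thm:rank}. In both cases it is enough to find one element of infinite order in each quotient, by the following observation.

\begin{lem}\label{lem:exhaust}
Let an abelian group $A$ be the union of subgroups $A_1\subset A_2\subset\cdots$. If every $A/A_m$ has an element of infinite order, then every $A/A_m$ contains $\Z^\infty$.
\end{lem}

\begin{proof}
Put $m_1=m$. Inductively choose $y_i$ of infinite order modulo $A_{m_i}$, and then $m_{i+1}>m_i$ with $y_i\in A_{m_{i+1}}$. A linear combination whose last non-zero coefficient is that of $y_i$ is non-zero modulo $A_{m_i}$, and hence modulo $A_m$.
\end{proof}

\subsection{Dehn surgery number}

\begin{proof}[Proof of Theorem \ref{thm:main}]
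Fix $k>288m$. Let $Y=Y_n(L_{2k})$ be as in Theorem \ref{thm:examples}, and put $a_0=1/(24\pi^2n^3)$. For every $j\ge1$, Proposition \ref{prop:props} gives
\[
a(\#_jY)\ge a_0,\qquad\Gamma_k(\#_jY)\le\Gamma_k(Y)+(j-1)\Gamma_0(Y)\le16a_0 .
\]
If $j[Y]\in\Theta_m$, then Theorem \ref{thm:ineq} gives $16a_0\ge ka_0/(18m)$, which is false. So $Y$ has infinite order modulo $\Theta_m$. Every homology sphere is surgery on a link, so Lemma \ref{lem:exhaust} applies.
\end{proof}

\subsection{Heegaard genus and the rank of the fundamental group}

Let $\Sigma=\Sigma(p_1,\dots,p_n)$ be a Seifert homology sphere, oriented as the boundary of its negative definite plumbing, and put $p=p_1\cdots p_n$. The central vertex of the plumbing has weight $-b$, where $b=\frac1p+\sum b_i/p_i$ with $0<b_i<p_i$.

We recall some facts from \cite{FS85,FS90,Fur90}; see also \cite{HK11}. The mapping cylinder $X_\Sigma$ of the Seifert fibration is a negative definite orbifold with boundary $\Sigma$. Its smooth locus has $H_1=0$, and has $H^2$ generated by the class $e$ of a line bundle $\mathcal L$ with $e^2=-1/p$. Instantons on $\mathcal L\oplus\R$ with trivial limit have energy $1/(4p)$ and index the Fintushel--Stern invariant $R(\Sigma)$. This equals $2b-3$ \cite{NZ85}. Finally, the Chern--Simons values of flat $SU(2)$ connections on $\Sigma$ lie in $\frac1{4p}\Z$.

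Write $\mathcal X(Y)$ for the space of conjugacy classes of irreducible $SU(2)$-representations of a homology sphere $Y$. It is compact and semialgebraic.

\begin{thm}\label{thm:seifert}
Suppose $R=R(\Sigma)\ge3$, and $j[\Sigma]=\sum[Y_i]$ in $\Theta^3_\Z$ for some $j\ge1$. Then $\dim\mathcal X(Y_i)\ge R-1$ for some $i$.
\end{thm}

\begin{proof}
Let $W$ be a homology cobordism from $\#_j\Sigma$ to $Z=\#_iY_i$. Take the boundary sum of $X_\Sigma$ with $j-1$ copies of the negative definite plumbing. Attach $W$, and then the reverse of $W$. The result is a negative definite orbifold $X$ with boundary $\#_j\Sigma$ that contains $Z$ as a hypersurface. Its smooth locus has $H_1=0$. Extend $\mathcal L$ trivially, and let $\mathcal M$ be the moduli space of instantons on $\mathcal L\oplus\R$ with trivial limit and energy $1/(4p)$.

The classes $\pm e$ are the only ones congruent to $e$ modulo $2$ with square $-1/p$. So $\mathcal M$ has exactly one reducible. As in \cite{FS85,Fur90}, for generic choices $\mathcal M$ is an $R$-manifold away from this point, whose link is $\mathbb{CP}^N$ with $2N=R-1$. Place the basepoint on $Z$. On the link, the basepoint $SO(3)$-bundle is the sum of the Hopf bundle and a trivial line. So its class $w_2^N$ evaluates to $1$ there.

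A bubble has energy at least $1/p_i>1/(4p)$ for some $i$, so no bubbling occurs. A non-constant trajectory on $\#_j\Sigma$ has energy at least $1/(4p)$. Hence a sequence leaving every compact subset of $\mathcal M$ loses all its energy along the end. A subsequence converges on compact subsets of $X$ to a flat connection whose limit has Chern--Simons value $1/(4p)$. The restriction of this flat connection to $Z$ has the same value, so it is irreducible on at least one $Y_i$.

Choose generators of each $\pi_1(Y_i)$ and take holonomies along them. Recall that the trivial representation of $\pi_1(Y_i)$ is isolated. Outside a compact set, $\mathcal M$ therefore splits into open and closed subsets $\mathcal M_i$, according to the first $i$ for which these holonomies are near a non-trivial representation. On $\mathcal M_i$ the basepoint bundle is pulled back from a neighborhood of $\mathcal X(Y_i)$ in the space of irreducible tuples modulo conjugation. We may take this neighborhood to deformation retract to $\mathcal X(Y_i)$.

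If $\dim\mathcal X(Y_i)<2N$ for all $i$, then $w_2^N$ vanishes outside a compact subset of $\mathcal M$. Truncating $\mathcal M$ and removing a cone around the reducible gives a compact manifold on whose boundary $w_2^N$ evaluates to $1$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
Let $p_1,\dots,p_{n-1}$ be the first terms of Sylvester's sequence $2,3,7,43,\dots$, and let $q$ be their product. Then $\sum_{i<n}1/p_i=1-1/q$. Put $p_n=q-1$. The $p_i$ are pairwise coprime and $\sum1/p_i=1+1/p$. So $b_i=p_i-1$, $b=n-1$ and $R(\Sigma)=2n-5$.

If $\pi_1(Y)$ has $m$ generators, then $\dim\mathcal X(Y)\le3m-3$. By Theorem \ref{thm:seifert}, the sphere $\Sigma(p_1,\dots,p_n)$ has infinite order modulo $\Theta'_m$ as soon as $2n-6>3m-3$. Now apply Lemma \ref{lem:exhaust}.
\end{proof}

The least number of elements that normally generate $\pi_1(Y)$ is a lower bound for both $S_D(Y)$ and the rank of $\pi_1(Y)$. A negative answer to the following would show at once that neither filtration stabilizes. Our methods do not decide it.

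\begin{ques}
Is there an $m$ such that $\Theta^3_\Z$ is generated by homology spheres whose fundamental groups are normally generated by $m$ elements?
\end{ques}

\end{document}
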